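\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\height}{ht}

\title{A positive proportion of monic odd-degree hyperelliptic curves have trivial Mordell--Weil group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Laga and Swaminathan used $2$-adic integration on symmetric squares to show that, for $g\geq 4$, a positive proportion of monic odd-degree hyperelliptic curves of genus $g$ over $\Q$ have no unexpected rational or quadratic points. We give a short proof that avoids Chabauty's method and works for all $g\geq 2$. By twisting by a product of two primes, we show that for a positive proportion of these curves the Jacobian has no nonzero rational point.
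\end{abstract}

\section{Introduction}

By Faltings' theorem~\cite{Fal83}, a curve of genus $g\geq 2$ over $\Q$ has finitely many rational points, and a typical member of a family is believed to have only the obvious ones. A basic test case is the family $\mc{F}_g$ of smooth projective curves
\[
C\colon y^2=f(x)=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1},\qquad a_i\in\Z,\quad \disc(f)\neq 0,
\]
ordered by $\height(C)=\max|a_i|^{1/i}$. The obvious rational point is the point at infinity $P_\infty$, and the obvious quadratic points are those with rational $x$-coordinate. All other rational or quadratic points are called \emph{unexpected}.

Poonen and Stoll~\cite{PS14} ruled out unexpected rational points on a positive proportion of $\mc{F}_g$ when $g\geq 3$. Laga and Swaminathan~\cite[Theorem~1]{LS24} ruled out unexpected rational and quadratic points together when $g\geq 4$. Both proofs allow the Jacobian to have positive rank, and use $2$-adic analysis to keep its nonzero rational points off a given subvariety. Here we arrange for there to be no such points in the first place.

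\subsection{Results}

For $\mc{G}\subset\mc{F}_g$, write $\mc{G}_X$ for the set of its members of height less than $X$. The \emph{lower density} of $\mc{G}$ is $\liminf_{X\to\infty}\#\mc{G}_X/\#\mc{F}_{g,X}$. Let $\delta_g$ be the lower density of the set of curves with no unexpected rational or quadratic points.

\begin{theorem}\label{thm-main}
We have $\delta_g>0$ for every $g\geq 2$.
\end{theorem}

For $g\geq4$ this is the main theorem of~\cite{LS24}. We deduce it from the following statement, which to our knowledge is new.

\begin{theorem}\label{thm-MW}
Let $g\geq 2$. The curves in $\mc{F}_g$ whose Jacobian $J$ satisfies $J(\Q)=0$ have positive lower density.
\end{theorem}

\subsection{Methods}

As in~\cite{PS14} and~\cite{LS24}, the deep input is the theorem of Bhargava and Gross~\cite{BG13} on the average size and equidistribution of $2$-Selmer groups. We use equidistribution at finitely many odd primes instead of at $2$. The average size already gives $\#\Sel_2J\leq 2$ for at least a third of the curves in a congruence class. Twisting by a bounded integer multiplies the height by a bounded factor, so it is enough to remove a single Selmer element by a bounded twist. There are three steps.
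\begin{enumerate}
\item We give $C$ a node at each prime of a large finite set $S$ of primes congruent to $3$ modulo $8$. Twisting by $pp'$, with $p,p'\in S$ distinct, then changes the local Selmer condition at $p$ exactly when $p'$ is a nonsquare modulo $p$; see \S\ref{sec-local}.
\item By quadratic reciprocity, the condition changes at exactly one of $p,p'$. The pigeonhole principle supplies a pair for which it changes nowhere else, and this twist has trivial Selmer group; see \S\ref{sec-crit}.
\item Step 2 requires that $\disc(f)$ have few repeated prime factors and that the Selmer element be nonzero at many primes of $S$. The first usually holds by an elementary count (\S\ref{sec-count}), and the second by equidistribution (\S\ref{sec-proof}).
\end{enumerate}
Thus the $2$-adic logarithm, the symmetric square and the power series estimates on residue polydisks in~\cite{LS24} are not needed. The main local calculation is the evaluation of the descent map at two points. We aim only at positivity: the constant our argument produces is much smaller than the bound $2^{-4g^2-6g-7}$ that the method of~\cite{LS24} yields for $g\geq4$.

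\subsection{Previous work}

Before~\cite{LS24}, Gunther and Morrow~\cite{GM19} bounded the number of unexpected quadratic points on a positive proportion of $\mc{F}_g$, subject to a transversality hypothesis. The analogue of Theorem~\ref{thm-MW} for elliptic curves is due to Bhargava and Shankar~\cite{BS15}, who used $3$-Selmer groups and root numbers.

Lowering a $2$-Selmer rank by a twist that alters one local condition is a technique of Mazur and Rubin~\cite{MR10}, building on Kramer~\cite{Kra81}. The last paragraph of the proof of Proposition~\ref{prop-crit} is their argument. It has been developed for hyperelliptic Jacobians by Yu~\cite{Yu16}; see also Koymans and Morgan~\cite{KM25}. In those works the twisting primes are chosen after the curve, whereas ours must come from a set fixed in advance.

Bhargava and Skinner~\cite{BSk14} combined a fixed twist with Selmer averages and equidistribution to produce elliptic curves of rank one. T.~and V.~Dokchitser~\cite[Appendix~A]{BGW17} used finitely many twists and a prime of nodal reduction to obtain both parities of the Selmer rank with positive density, and this suggested our use of nodes. Our pigeonhole step makes it unnecessary to invoke the squarefree sieve of~\cite{BSW22}.

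\section{Local conditions under quadratic twisting}\label{sec-local}

This section recalls $2$-descent and determines how twisting affects the local conditions. Fix $g\geq2$, and let $C\colon y^2=f(x)$ be a curve in $\mc{F}_g$ with Jacobian $J$.

For an integer $d\geq1$, let $J^d$ be the Jacobian of $C^d\colon dy^2=f(x)$, a curve which also has the monic model $y^2=d^{2g+1}f(x/d)$. The map $(x,y)\mapsto(x,y\sqrt d)$ identifies the Galois modules $J^d[2]$ and $J[2]$. For a place $v$ of $\Q$, let $W_v^d$ be the image of the Kummer map $\kappa^d\colon J^d(\Q_v)\to\HH^1(\Q_v,J[2])$. Then $J^d(\Q)/2J^d(\Q)$ injects into
\[
\Sel_2J^d=\{c\in\HH^1(\Q,J[2])\mid c_v\in W_v^d\text{ for all }v\}.
\]
We drop the superscript when $d=1$. We use three standard facts; see~\cite[Chapter~I]{Mil06} for the first and~\cite{Sch95}, \cite[\S4]{Sto01} for the others.
\begin{itemize}
\item[(D1)] The group $W_v$ is its own orthogonal complement under the local Tate pairing $\langle\ ,\ \rangle_v$. For all $c,c'\in\HH^1(\Q,J[2])$ we have $\sum_v\langle c_v,c'_v\rangle_v=0$.
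\item[(D2)] If $\ell$ is an odd prime and $f$ has $s$ irreducible factors over $\Q_\ell$, then $\#W_\ell^d=\#J(\Q_\ell)[2]=2^{s-1}$.
\item[(D3)] Let $L=\Q_v[x]/(f)$, and let $\theta\in L$ be the class of $x$. There is an embedding $\HH^1(\Q_v,J[2])\hookrightarrow L^\times/L^{\times2}$, independent of $d$, under which
\[
\kappa^d((x,y)-P_\infty)=d(x-\theta)\qquad\text{for }(x,y)\in C^d(\Q_v)\text{ with }y\neq0.
\]
If $f=qh$ with $q,h\in\Q_v[x]$ monic and $\deg q$ even, and $T$ is the $2$-torsion point $\sum_{q(\alpha)=0}((\alpha,0)-P_\infty)$, then $\kappa^d(T)=(-dh(\theta),q(\theta))$ in $L=\Q_v[x]/(q)\times\Q_v[x]/(h)$.
\end{itemize}
We also use a standard fact about N\'eron models~\cite[\S9.5, Theorem~1]{BLR90}.
\begin{itemize}
\item[(N)] If a flat projective curve over $\Z_\ell$ is regular and has geometrically integral fibers, then its $\mathrm{Pic}^0$ is the N\'eron model of the Jacobian of its generic fiber.
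\end{itemize}

The first lemma is well known (cf.~\cite[\S4]{Sto01}).

\begin{lemma}\label{lem-same}
We have $W_v^d=W_v$ if $d$ is a square in $\Q_v$, or if $v=\ell$ is an odd prime with $\ell\nmid d$ and $\ell^2\nmid\disc(f)$.
\end{lemma}
\begin{proof}
The first case is clear. In the second, the Weierstrass model of $C^d$ over $\Z_\ell$ is regular because its discriminant has valuation at most $1$, and its fibers are geometrically integral because $\deg f$ is odd. By (N), the N\'eron model of $J^d$ has connected fibers, so multiplication by $2$ on it is \'etale and surjective. Hence $W_\ell^d$ lies in the unramified subgroup of $\HH^1(\Q_\ell,J[2])$. That subgroup has order $\#J(\Q_\ell)[2]$, so it equals $W_\ell^d$ by (D2). The same applies to $d=1$.
\end{proof}

Let $S$ be a finite set of primes $p$ satisfying
\[
p\equiv3\pmod 8\qquad\text{and}\qquad p\equiv1\pmod{2g-1}.
\]
By Dirichlet's theorem, $S$ may be as large as we like. For each $p\in S$ fix a primitive root $r_p$ modulo $p$. It is a nonsquare modulo $p$, and $x^{2g-1}-r_p$ is irreducible over $\F_p$ by Kummer theory.

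\begin{definition}\label{def-adm}
The curve $C\colon y^2=f(x)$ is \emph{$S$-admissible} if
\[
f\equiv x^{2g+1}+2\pmod 4\qquad\text{and}\qquad f\equiv(x^2-p)(x^{2g-1}-r_p)\pmod{p^2}\quad\text{for all }p\in S.
\]
\end{definition}

The condition at $2$ serves only to exclude torsion points.

\begin{lemma}\label{lem-adm}
Let $C$ be $S$-admissible, and let $p\in S$. Then:
\begin{enumerate}
\item[$(a)$] $J(\Q_2)$ is a pro-$2$ group.
\item[$(b)$] $p^2\nmid\disc(f)$, and $\#W_p^d=2$ for every $d$.
\item[$(c)$] If $d=pu$ with $p\nmid u$, then $W_p^d=W_p$ if and only if $u$ is a square modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ The special fiber of the Weierstrass model over $\Z_2$ is the rational curve $y^2=x^{2g+1}$, whose only singularity is the cusp at the origin. Its $\mathrm{Pic}^0$ is therefore unipotent. The model is regular at the cusp, since $y^2-f(x)\notin(2,x,y)^2$. By (N), $J(\Q_2)$ is an extension of a finite $2$-group by the kernel of reduction, which is pro-$2$.

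$(b)$ By Hensel's lemma, $f=qh$ with monic $q,h\in\Z_p[x]$ congruent modulo $p^2$ to $x^2-p$ and $x^{2g-1}-r_p$. The discriminant of $q$ has valuation $1$, while that of $h$ and the resultant of $q$ and $h$ are units. So $p^2\nmid\disc(f)$. Both factors are irreducible, so $\#W_p^d=2$ by (D2).

$(c)$ We apply (D3) and look at components in the ramified quadratic field $K=\Q_p[x]/(q)$. In $K$, the element $\theta$ is a uniformizer with $\theta^2/p\equiv1\pmod p$, so $p$ is a square. Moreover, $-h(\theta)\equiv r_p\pmod\theta$ is a nonsquare unit. Hence $\kappa(T)=(-h(\theta),q(\theta))$ is the nonzero element of $W_p$.

If $u$ is a square modulo $p$, then $d$ is a square in $K$. Thus $\kappa^d(T)=\kappa(T)$, and $W_p^d=W_p$. If $u$ is a nonsquare, then $f(0)/d\equiv r_p/u$ is a nonzero square modulo $p$, so $C^d$ has a $\Q_p$-point with $x=0$. The $K$-component of its image in $W_p^d$ is $-d\theta$. This has odd valuation, so the image does not lie in $W_p$.
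\end{proof}

\section{A criterion for a bounded twist to have trivial Mordell--Weil group}\label{sec-crit}

We now assemble the local results. Let $B(C)$ be the set of odd primes $\ell$ with $\ell^2\mid\disc(f)$, and let $D$ be the finite set consisting of $1$ and the products of two distinct primes of $S$.

\begin{proposition}\label{prop-crit}
Let $C$ be $S$-admissible, and let $k\geq0$ be an integer. Suppose that:
\begin{enumerate}
\item[\textup{(i)}] $\#\Sel_2J\leq2$;
\item[\textup{(ii)}] $\#B(C)\leq k$; and
\item[\textup{(iii)}] every nonzero $c\in\Sel_2J$ has $c_p\neq0$ for more than $2^k$ primes $p\in S$.
\end{enumerate}
Then $J^d(\Q)=0$ for some $d\in D$.
\end{proposition}
\begin{proof}
Every $d\in D$ is positive and congruent to $1$ modulo $8$, so it is a square in $\mathbb{R}$ and in $\Q_2$. It suffices to find $d\in D$ with $\Sel_2J^d=0$. Indeed, $J^d(\Q)$ is then a $2$-divisible subgroup of the pro-$2$ group $J^d(\Q_2)\simeq J(\Q_2)$, hence trivial. If $\Sel_2J=0$ we take $d=1$, so assume that $\Sel_2J=\{0,c\}$ with $c\neq0$.

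By Lemma~\ref{lem-adm}$(b)$, the sets $S$ and $B(C)$ are disjoint. The vector of Legendre symbols $\big((\frac p\ell)\big)_{\ell\in B(C)}$ therefore takes at most $2^k$ values as $p$ runs over $S$. By (iii), there are distinct $p,p'\in S$ with the same vector such that $c_p$ and $c_{p'}$ are nonzero. Since $p\equiv p'\equiv3\pmod4$, quadratic reciprocity lets us label them so that
\[
\Big(\frac{p}{p'}\Big)=1\qquad\text{and}\qquad\Big(\frac{p'}{p}\Big)=-1.
\]
Put $d=pp'$. This is a square at $\infty$, at $2$ and at every prime of $B(C)$, so Lemma~\ref{lem-same} gives $W_v^d=W_v$ for $v\neq p,p'$. Lemma~\ref{lem-adm} gives $W_{p'}^d=W_{p'}$ and $W_p^d\cap W_p=0$. Thus the local conditions differ only at $p$.

Let $c'\in\Sel_2J^d$. For $v\neq p$, both $c_v$ and $c'_v$ lie in $W_v$, so they pair to zero. By (D1), $\langle c_p,c'_p\rangle_p=0$ as well. Since $c_p$ generates $W_p$, we get $c'_p\in W_p^\perp\cap W_p^d=W_p\cap W_p^d=0$. It follows that $c'\in\Sel_2J$ and $c'\neq c$, so $c'=0$.
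\end{proof}

\section{Controlling the repeated prime factors of the discriminant}\label{sec-count}

Here we show that condition (ii) usually holds with a value of $k$ that does not depend on $S$. We use the normalization of~\cite{BG13}. Let $\mc{E}_g\subset\mc{F}_g$ consist of the curves with $a_1=0$ for which no prime $\ell$ satisfies $\ell^{2i}\mid a_i$ for all $i$, and let $\mc{G}$ be the set of $S$-admissible curves in $\mc{E}_g$.

Since $g\geq2$, Definition~\ref{def-adm} is compatible with $a_1=0$. It prescribes one residue class of $(a_2,\dots,a_{2g+1})$ modulo $m=4\prod_{p\in S}p^2$. Writing $w=2+3+\dots+(2g+1)$, M\"obius inversion gives $\#\mc{G}_X\sim(2/m)^{2g}X^w\prod_{\ell\nmid m}(1-\ell^{-2w})$. In particular,
\begin{equation}\label{eq-count}
\#\mc{G}_X\geq m^{-2g}X^w\qquad\text{for all large }X.
\end{equation}
By an \emph{average} over a family we mean the $\limsup$, as $X\to\infty$, of the averages over its members of height less than $X$.

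\begin{lemma}\label{lem-sieve}
The average of $\#B(C)$ over $\mc{G}$ is at most a constant $A_g>0$ depending only on $g$.
\end{lemma}
\begin{proof}
Implied constants in this proof depend only on $g$. Let $X\geq m$ be large enough for~\eqref{eq-count} to hold. For $C\in\mc{G}_X$ we have $0<|\disc(f)|\ll X^{2g(2g+1)}$, so $B(C)$ contains $O(1)$ primes greater than $X^{1/2}$. It contains no prime dividing $m$.

Now let $\ell\leq X^{1/2}$ be a prime not dividing $m$. The generic discriminant is irreducible over $\Q$ and invariant under translation of $x$, so it stays irreducible on setting $a_1=0$. The resulting hypersurface in $\mathbb{A}^{2g}$ thus has $O(\ell^{2g-1})$ smooth points and $O(\ell^{2g-2})$ singular points over $\F_\ell$. A smooth point has $\ell^{2g-1}$ lifts to a zero modulo $\ell^2$, and a singular point has at most $\ell^{2g}$. So there are $O(\ell^{4g-2})$ zeros modulo $\ell^2$.

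Since $m\ell^2\leq X^2$, each residue class modulo $m\ell^2$ contains $O((m\ell^2)^{-2g}X^w)$ members of $\mc{G}_X$. By~\eqref{eq-count}, the proportion of $C\in\mc{G}_X$ with $\ell\in B(C)$ is $O(\ell^{-2})$. Summing over $\ell$ proves the lemma.
\end{proof}

\section{Proofs of Theorems~\ref{thm-main} and~\ref{thm-MW}}\label{sec-proof}

Conditions (i) and (iii) come from the following result. Part $(a)$ is the congruence version of~\cite[Theorem~1.1]{BG13}. Part $(b)$ is~\cite[Theorem~12.4]{BG13}, which applies at every place and at finitely many places simultaneously, as recorded in~\cite[\S8]{PS14}. We need only the upper bounds.

\begin{theorem}[Bhargava--Gross]\label{thm-BG}
Let $\mc{H}\subset\mc{E}_g$ be a nonempty subset defined by finitely many congruence conditions.
\begin{enumerate}
\item[$(a)$] The average of $\#\Sel_2J$ over $\mc{H}$ is at most $3$.
\item[$(b)$] Let $S$ be a finite set of primes. Suppose that for each $p\in S$ the family $\mc{H}$ lies in a sufficiently small $p$-adic disk around a separable polynomial, so that the groups $\prod_{p\in S}W_p$ for $C\in\mc{H}$ are all naturally identified with one group $\Gamma$. Then for each $\gamma\in\Gamma$, the average over $\mc{H}$ of the number of nonzero $c\in\Sel_2J$ with $(c_p)_{p\in S}=\gamma$ is at most $2/\#\Gamma$.
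\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-MW}]
Fix an integer $k\geq10A_g$. Then choose $S$ with $N=\#S$ so large that
\begin{equation}\label{eq-N}
2^{1-N}\sum_{j=0}^{2^k}\binom Nj\leq\frac1{10}.
\end{equation}
We bound the upper density in $\mc{G}$ of the curves that fail each condition of Proposition~\ref{prop-crit}.
\begin{enumerate}
\item[(i)] A curve failing (i) has at least $3$ nonzero Selmer elements, and the average number is at most $2$ by Theorem~\ref{thm-BG}$(a)$. These curves have upper density at most $2/3$.
\item[(ii)] By Lemma~\ref{lem-sieve}, the curves failing (ii) have upper density at most $1/10$.
\item[(iii)] By Lemma~\ref{lem-adm}$(b)$, the congruence at each $p\in S$ defines a compact set of separable $p$-adic polynomials. So $\mc{G}$ is a finite disjoint union of families to which Theorem~\ref{thm-BG}$(b)$ applies. Each $W_p$ has order $2$, so on every piece $\Gamma$ is canonically $\F_2^S$. Summing over the $\gamma$ with at most $2^k$ nonzero coordinates and using~\eqref{eq-N}, we find that the curves failing (iii) have upper density at most $1/10$.
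\end{enumerate}
These bounds add up to less than $1$. From now on, constants may depend on $g$ and on the fixed set $S$. By~\eqref{eq-count} and Proposition~\ref{prop-crit}, for all large $X$ there are $\gg X^w$ pairs $(C,d)\in\mc{G}_X\times D$ with $J^d(\Q)=0$.

It remains to restore the coefficient $a_1$. For each such pair and each integer $0\leq t<X$, the equation
\[
y^2=d^{2g+1}f\big((x+t)/d\big)
\]
defines a member of $\mc{F}_g$ isomorphic to $C^d$, of height less than $MX$ for a constant $M$. Its coefficient $a_1$ is $(2g+1)t$, which determines $t$, so each member arises at most $\#D$ times. Hence $\mc{F}_{g,MX}$ contains $\gg X^{w+1}$ curves whose Jacobian has no nonzero rational point. Since $\#\mc{F}_{g,MX}\ll X^{w+1}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Theorem~\ref{thm-MW}, it suffices to show that a curve $C\in\mc{F}_g$ with $J(\Q)=0$ has no unexpected points. Let $P\neq P_\infty$ be a point of degree $e\leq2$ over $\Q$, and let $E$ be the sum of its Galois conjugates. Then $E-eP_\infty$ is the divisor of some $\phi\in\Q[x]\oplus\Q[x]y$. The functions $x$ and $y$ have poles of orders $2$ and $2g+1$ at $P_\infty$, so $\phi$ is a polynomial in $x$ of degree $e/2$. Therefore $e=2$ and $x(P)\in\Q$, as required.
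\end{proof}

The last argument applies to every $e\leq2g$. On the same curves, each point $P\neq P_\infty$ of degree $e\leq2g$ thus has $e$ even and lies over a point of degree $e/2$ on $\mathbb{P}^1$.

\end{document}
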